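\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\gap{\operatorname{gap}}
\newcommand\sep{\operatorname{sep}}
\newcommand\adj{\operatorname{adj}}
\newcommand\re{\operatorname{Re}}
\newcommand\Id{\mathrm{Id}}
\newcommand\ii{\mathrm i}

\title{Pseudospectral shattering by discrete random noise:\\ an approach through stable rows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Adding polynomially small Gaussian noise to an $n$ by $n$ matrix separates its eigenvalues by $n^{-O(1)}$ and makes the condition number of its eigenvectors at most $n^{O(1)}$. This effect is called pseudospectral shattering, and the known proofs use a density for the noise. We prove that no density is needed. Shattering holds for every matrix of polynomial norm and for iid noise with any non-constant distribution having a finite positive moment, including random signs. It also holds for sparse sign noise with $n^{\alpha}$ nonzero entries per row, for any $\alpha>0$, and it fails with $n^{o(1)}$ entries per row. As an application, sparse random directed graphs have simple, well-conditioned eigenvalues. The proof combines Wood's notion of a stable set of rows with a Lindeberg replacement that is repeated at several scales.
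\end{abstract}

\section{Introduction}

Let $A$ be an $n$ by $n$ complex matrix with eigenvalues $\lambda_1,\dots,\lambda_n$, listed with multiplicity. Its \emph{minimum gap} and its \emph{eigenvector condition number} are
$$\gap(A):=\min_{i\ne j}|\lambda_i-\lambda_j|,\qquad
\kappa_V(A):=\inf\{\|V\|\,\|V^{-1}\| : V^{-1}AV\text{ is diagonal}\}.$$
By the Bauer--Fike theorem, every eigenvalue of $A+E$ lies within $\kappa_V(A)\|E\|$ of an eigenvalue of $A$. Consequently, if
\begin{equation}\label{e:shatter}
\gap(A)\ge n^{-B}\qquad\text{and}\qquad \kappa_V(A)\le n^{B},
\end{equation}
then the pseudospectrum of $A$ at level $n^{-2B}/3$ lies in $n$ disjoint disks, one for each eigenvalue. Following \cite{BGKS}, one says that the pseudospectrum is \emph{shattered}.

A fixed matrix can be very far from satisfying \eqref{e:shatter}: a Jordan block has $\gap=0$ and $\kappa_V=\infty$. Davies \cite{Davies} asked how much a small perturbation can reduce $\kappa_V$, and Banks, Kulkarni, Mukherjee, and Srivastava \cite{BKMS} proved his conjecture by adding complex Gaussian noise. Banks, Garza-Vargas, Kulkarni, and Srivastava \cite{BGKS} showed that polynomially small complex Gaussian noise gives \eqref{e:shatter} with high probability, and used this to diagonalize matrices in nearly matrix multiplication time. These estimates were extended to real noise and to entries with bounded densities in \cite{BGKSreal,JSSreal} (see also \cite{ErdosJi}). Shah, Srivastava, and Zeng \cite{SSZ} extended them to sparse noise whose nonzero entries are complex Gaussian.

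All of these results use a density, and they leave open the following question. Does $M+n^{-10}X$ satisfy \eqref{e:shatter} when $\|M\|\le1$ and $X$ is a matrix of random signs?

For the least singular value, the corresponding question was answered by Tao and Vu \cite{TVcirc,TVsmooth}. Gap bounds for discrete Hermitian matrices are also known \cite{TVsimple,NTV}, but they rely on eigenvalue interlacing. In the non-Hermitian case, the closest results are those of Ge \cite{Ge} and of Luh and O'Rourke \cite{LuhORourke}. They bound the gaps of dense iid matrices, including adjacency matrices of dense random directed graphs, but do not allow a general shift $M$ that is much larger than the noise. To our knowledge, neither inequality in \eqref{e:shatter} was known for such a shift and sign noise.

The difficulty is that a double eigenvalue can occur anywhere. A union bound over a fine net of locations needs probability estimates that decay faster than the net grows. With discrete noise and a large shift, the small singular values do not obey the Gaussian estimates \cite{TVsmooth,JSSdisc}.

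Our starting point is the method that Wood \cite{Wood} used to remove a density assumption from a different problem, the limiting spectral distribution of a matrix plus small noise. It is based on the following notion.

\begin{definition}[$\epsilon$-stable, \cite{Wood}]\label{d:stable}
A finite family of vectors is \emph{$\epsilon$-stable} if each member is at distance at least $\epsilon$ from the span of the other members.
\end{definition}

In \cite{Wood}, the rows of the shifted matrix are split into a large stable family and a few exceptional rows. A perturbation much smaller than $\epsilon$ has little effect on the stable rows, and the exceptional rows can be discarded. We use the same splitting, but the perturbation is now a change in the spectral parameter $z$. If all but $K$ rows of $A-z_0\Id$ are stable, then the eigenvalue problem on a whole disk around $z_0$ reduces to a $K$ by $K$ problem for the exceptional rows. We show that $K$ can be taken constant. The radius of the disk does not depend on the gap we want to prove, which removes the need for a fine net.

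Our assumption on the noise is the following. The distribution may depend on $n$.

\begin{definition}[noise matrix]\label{d:noise}
An $n$ by $n$ random matrix $X$ is an \emph{$(\alpha,\gamma)$-noise matrix} if its entries have modulus at most $n^\gamma$, its diagonal is independent of its off-diagonal part, and its off-diagonal entries are iid copies of a complex random variable $\xi$ with
$$\P\big(|\xi-\xi'|\ge n^{-\gamma}\big)\ge n^{-1+\alpha}.$$
Here $\xi'$ is an independent copy of $\xi$.
\end{definition}

\begin{theorem}[Shattering without a density]\label{t:main}
For all $\alpha,\gamma,q>0$ there are $B$ and $n_0$ with the following property. Let $n\ge n_0$, let $M$ be an $n$ by $n$ complex matrix with $\|M\|\le n^\gamma$, and let $X$ be an $(\alpha,\gamma)$-noise matrix. Then, with probability at least $1-n^{-q}$,
$$\gap(M+X)\ge n^{-B}\qquad\text{and}\qquad\kappa_V(M+X)\le n^B.$$
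\end{theorem}

The main new step concerns the exceptional rows. Replacing their random signs by Gaussians, by Lindeberg's method, leaves an error $n^{-c}$ with $c$ small. This is too large for a union bound over the disks. However, in a block of $O(\log n)$ signs, almost every sign pattern can be paired with another that has nearly the same effect on the $K$ by $K$ problem. The choice between the two is a new random sign, whose effect can be made smaller than any prescribed power of $n$. We apply the replacement to such signs at a sequence of finer and finer scales, and the resulting probability bounds multiply.

Several ingredients come from earlier work. The reduction to a small matrix is a Schur complement, or Grushin problem \cite{SZ}. Proposition~\ref{p:poor} is a version of Tao and Vu's treatment of rich vectors \cite{TVcirc}. Its proof uses their pigeonholing over scales, along with Fourier and sumset arguments in the style of Hal\'asz \cite{Halasz} and Nguyen and Vu \cite{NV}. The end of Lemma~\ref{l:gauss} is a simple case of the quantitative Sard theorem of Yomdin \cite{Yomdin}. Anti-concentration of random sums in semialgebraic sets, which appears in Lemma~\ref{l:lind}, has been studied by Fox, Kwan, and Spink \cite{FKS}. We prove the versions of all these tools that we need.

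Section~\ref{S:app} gives three applications, one of which shows that the sparsity allowed in Definition~\ref{d:noise} cannot be improved. In Section~\ref{S:local} we reduce Theorem~\ref{t:main} to a statement about one disk, Proposition~\ref{p:local}, which is proved in Section~\ref{S:pflocal}. That proof uses a replacement estimate from Section~\ref{S:replace} and stability estimates from Section~\ref{S:stab}. The applications are proved in Section~\ref{S:apppf}.

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $s_1\ge s_2\ge\cdots$ for singular values. Row $i$ of a matrix $A$ is $A_i$, and $A_I$ is the submatrix formed by the rows in $I$. A \emph{constant} may depend on $\alpha,\gamma,q$ and on constants chosen earlier, but not on $n$, on the fixed matrix, or on the distribution of the noise. We always assume that $n$ is large in terms of the constants.

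\section{Applications to sign matrices and directed graphs}\label{S:app}

The first application answers the question in the introduction.

\begin{theorem}[A fixed distribution]\label{t:fixed}
Let $x$ be a non-constant complex random variable with $\E|x|^\theta<\infty$ for some $\theta>0$, and let $X_n$ have iid entries distributed as $x$. For all $\gamma,q>0$ there is $B$ such that the following holds for large $n$. If $\|M\|\le n^\gamma$ and $n^{-\gamma}\le\delta\le1$, then $M+\delta X_n$ satisfies \eqref{e:shatter} with probability at least $1-n^{-q}$.
\end{theorem}

\begin{proof}[Sketch]
Truncate $x$ at a power of $n$ and apply Theorem~\ref{t:main}. See Subsection~\ref{ss:fixed} for details.
\end{proof}

The next result determines how sparse a sign perturbation can be.

\begin{theorem}[Sparse signs]\label{t:sparse}
Let $X_n$ have iid entries equal to $1$, $-1$, and $0$ with probabilities $p/2$, $p/2$, and $1-p$.
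\begin{itemize}
\item[\emph{(i)}] For all $\alpha,\gamma,q>0$ there is $B$ such that the following holds for large $n$. If $np\ge n^\alpha$ and $\|M\|\le n^\gamma$, then $M+n^{-\gamma}X_n$ satisfies \eqref{e:shatter} with probability at least $1-n^{-q}$.
\item[\emph{(ii)}] If $np\le n^{o(1)}$, $\gamma\ge2$, and $M=\operatorname{diag}(0,0,1,\dots,1)$, then for every $B$ we have $\gap(M+n^{-\gamma}X_n)<n^{-B}$ with probability tending to $1$.
\end{itemize}
\end{theorem}

\begin{proof}[Sketch]
Part (i) is a case of Theorem~\ref{t:main}. In part (ii), the double eigenvalue $0$ can be split only by walks in the support of $X_n$ that start and end in $\{1,2\}$, and all such walks are long. See Subsection~\ref{ss:sparse} for details.
\end{proof}

Luh and Vu \cite{LuhVu} proved that undirected random graphs of polynomial average degree have simple spectrum. We obtain the directed version, which extends the dense case in \cite{LuhORourke}. The proof is in Subsection~\ref{ss:fixed}.

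\begin{theorem}[Directed graphs]\label{t:graph}
Let $A_n$ be the adjacency matrix of a directed graph on $n$ vertices, without loops, in which each edge is present independently with probability $p$. For all $\alpha,q>0$ there is $B$ such that, if $n$ is large and $\min\{p,1-p\}\ge n^{-1+\alpha}$, then $A_n$ satisfies \eqref{e:shatter} with probability at least $1-n^{-q}$.
\end{theorem}

\begin{remark}
The exponent $B$ given by our proof grows quickly with $\gamma$, $q$, and $1/\alpha$. For Gaussian noise of size $\delta$, the bounds in \cite{BGKS} are fixed powers of $n/\delta$ for all small $\delta$. We do not prove such a uniform bound for discrete noise, and we make no claim when $\delta$ is smaller than every power of $n$.
\end{remark}

\section{The local approach to proving shattering}\label{S:local}

The proof does not use that $M-z\Id$ is linear in $z$, so we prove a more general theorem. It also covers matrix pencils and polynomial eigenvalue problems. A function is called holomorphic on a closed disk if it is holomorphic on a neighborhood of the disk.

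\begin{theorem}\label{t:holo}
For all $\alpha,\gamma,q>0$ there is a constant $B$ such that the following holds for large $n$. Let $F$ be a holomorphic $n$ by $n$ matrix function on $|z|\le2$ with $\|F(z)\|\le n^\gamma$, let $X$ be an $(\alpha,\gamma)$-noise matrix, and let $A(z)=F(z)+X$. With probability at least $1-n^{-q}$, every zero $\lambda$ of $\det A$ with $|\lambda|\le1$ is simple, and
$$A(z)\text{ is invertible with }\|A(z)^{-1}\|\le \frac{n^B}{|z-\lambda|}\qquad\text{whenever } 0<|z-\lambda|\le n^{-B}.$$
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $R=2n^{\gamma+1}\ge\|M+X\|$. Apply Theorem~\ref{t:holo} to $F(z)=M-Rz\Id$, with $\gamma+2$ in place of $\gamma$. The eigenvalues $R\lambda$ of $M+X$ are then simple and $Rn^{-B}$-separated. The spectral projector at $R\lambda$ is $-\lim_{z\to\lambda}R(z-\lambda)A(z)^{-1}$, so its norm is at most $Rn^B$. If the columns of $V$ are unit eigenvectors, then the norms of the rows of $V^{-1}$ are the norms of these projectors. Hence $\|V\|\,\|V^{-1}\|\le nRn^B$.
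\end{proof}

We now fix notation for Sections~\ref{S:local}--\ref{S:stab}. We may assume $\alpha\le1/2$. We condition on the diagonal of $X$ and absorb it into $F$, so that $X$ has zero diagonal and independent rows. Put
$$L=n^{\gamma+2},\qquad p_0=n^{-1+\alpha},\qquad N=\lfloor n^{\alpha/2}\rfloor.$$
Every row of $X$ has norm at most $L$. By Cauchy's estimate,
\begin{equation}\label{e:L}
\|A(z)\|\le L\quad\text{and}\quad\|A(z)-A(z')\|\le L|z-z'|\qquad\text{for }|z|,|z'|\le3/2.
\end{equation}
We may generate each off-diagonal entry by choosing one of two independent copies $\xi,\xi'$ with a fair coin. Thus
\begin{equation}\label{e:sym}
X_{ij}=\hat x_{ij}+\sigma_{ij}\tilde x_{ij},
\end{equation}
where $\hat x_{ij}=(\xi+\xi')/2$, $\tilde x_{ij}=(\xi-\xi')/2$, and the $\sigma_{ij}$ are independent uniform signs. A position $(i,j)$ is \emph{active} if $|\tilde x_{ij}|\ge2/L$. Off-diagonal positions are active independently, each with probability at least $p_0$.

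\subsection{Stable rows at every point of a grid}

If $y_1,\dots,y_k$ are $\epsilon$-stable, then $|\sum c_iy_i|\ge\epsilon\max|c_i|$. So the matrix $Y$ with these rows satisfies
\begin{equation}\label{e:stabsv}
s_k(Y)\ge\epsilon/\sqrt k.
\end{equation}
We regard the restriction of a row to a subspace $W\subset\C^n$ as a vector in the dual of $W$. The following estimate is proved in Section~\ref{S:stab}.

\begin{proposition}\label{p:tall}
For every constant $a\ge2$ there is a constant $b=b(a)>0$ such that the following holds for every constant $D$. Fix $|z|\le3/2$, a subspace $W\subset\C^n$, a set $I$ of rows, and an integer $r$ with $n-D\le r<\min\{\dim W,|I|\}$. The probability that no $r+1$ of the vectors $A_i(z)|_W$, $i\in I$, form an $n^{-b}$-stable family is at most
$$2n^{-(a-1)(|I|-r)}.$$
\end{proposition}

Let $\epsilon=n^{-b(2)}$ and $r_*=\epsilon/(2nL)$. Choose an $(r_*/n)$-net $\mathcal Z$ of the closed unit disk with $|\mathcal Z|\le n^{c_0}$, where $c_0$ is a constant, and set
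$$K=\lceil c_0+q\rceil+2.$$
Apply Proposition~\ref{p:tall} to all $n$ rows with $a=2$, $W=\C^n$, and $r=n-K-1$. With probability at least $1-n^{-q-1}$,
\begin{equation}\label{e:grid}
\text{for every $z_0\in\mathcal Z$, some $n-K$ rows of $A(z_0)$ are $\epsilon$-stable.}
\end{equation}

\subsection{Reduction to the exceptional rows}

Fix $z_0\in\mathcal Z$ and a set $I$ of $n-K$ rows, and suppose that these rows of $A(z_0)$ are $\epsilon$-stable. For $|w|\le1$ write
$$z=z_0+r_*w,\qquad Y(w)=A_I(z),\qquad Z(w)=A_{I^c}(z).$$
Let $Y^+$ be the pseudoinverse of $Y(0)$, so that $Y(0)Y^+=\Id$ and $\|Y^+\|\le\sqrt n/\epsilon$. Let the $K$ columns of $V_0$ be an orthonormal basis of $\ker Y(0)$. By \eqref{e:L}, we have $\|Y^+(Y(w)-Y(0))\|\le1/2$. Therefore
$$U(w)=\big(\Id+Y^+(Y(w)-Y(0))\big)^{-1}$$
is holomorphic, has singular values in $[2/3,2]$, and satisfies $Y(w)U(w)=Y(0)$. Define
$$V(w)=U(w)V_0,\qquad T(w)=Z(w)V(w).$$
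The function $V$ depends only on the rows in $I$, and $Y(w)V(w)=0$. The matrix $T(w)$ is $K$ by $K$ and has norm at most $2L$. With the rows in $I$ listed first,
\begin{equation}\label{e:schur}
A(z)\,U(w)\begin{pmatrix}Y^+&V_0\end{pmatrix}=\begin{pmatrix}\Id&0\\ Z(w)U(w)Y^+&T(w)\end{pmatrix}.
\end{equation}

For any $K$ by $K$ matrix function $T$ that is holomorphic on $|w|\le2/n$, put
$$\sep(T)=\min_{|w|\le1/n}\max\{|g(w)|,|g'(w)|\},\qquad\text{where }g=\det T.$$
This quantity vanishes exactly when $g$ has a multiple zero in $|w|\le1/n$. If $T_1$ and $T_2$ have norm at most $n^c$ on $|w|\le2/n$, where $c\ge0$, then Cauchy's estimate gives
\begin{equation}\label{e:lip}
|\sep(T_1)-\sep(T_2)|\le n^{Kc+2}\sup_{|w|\le2/n}\|T_1(w)-T_2(w)\|.
\end{equation}

\begin{proposition}\label{p:local}
For every constant $q'>0$ there is a constant $B'$ such that, for each fixed $z_0\in\mathcal Z$ and each fixed set $I$ of $n-K$ rows,
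$$\P\big(\text{the rows of $A_I(z_0)$ are $\epsilon$-stable and }\sep(T)\le n^{-B'}\big)\le n^{-q'}.$$
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:holo}]
Take $q'=c_0+K+q+1$. With probability at least $1-n^{-q}$, the event \eqref{e:grid} holds and $\sep(T)>n^{-B'}$ for every stable pair $(z_0,I)$.

Let $\lambda$ be a zero of $\det A$ with $|\lambda|\le1$. Write $\lambda=z_0+r_*w_0$ with $z_0\in\mathcal Z$ and $|w_0|\le1/n$, and choose $I$ by \eqref{e:grid}. By \eqref{e:schur}, the function $g=\det T$ is $\det A$ times a nonvanishing holomorphic function. Hence $g(w_0)=0$, so $|g'(w_0)|>n^{-B'}$, and $\lambda$ is simple.

Since $|g''|\le n^{O(1)}$ on $|w|\le1/2$, we have $|g(w)|\ge n^{-B'}|w-w_0|/2$ on a disk of radius $n^{-O(1)}$ around $w_0$. Finally, \eqref{e:schur} and Cramer's rule give
$$\|A(z)^{-1}\|\le n^{O(1)}\big(1+\|T(w)^{-1}\|\big)\le n^{O(1)}/|g(w)|,$$
which is the required bound.
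\end{proof}

\section{Proof of Proposition~\ref{p:local}}\label{S:pflocal}

We will use two propositions, proved in Sections~\ref{S:replace} and~\ref{S:stab} respectively. The first handles a single scale. It is essential that the exponent $1/20$ in it does not depend on $c$. We write $e_1,\dots,e_K$ for the standard column vectors in $\C^K$.

\begin{proposition}\label{p:scale}
For every constant $c>0$ there is a constant $c'$ with the following property. Let $T$ be a $K$ by $K$ matrix function, and let $f_{ij}$, for $i\le K$ and $j\le N$, be $1$ by $K$ matrix functions. Suppose they are all deterministic, holomorphic on $|w|\le1$, and of norm at most $n^c$ there. Suppose also that for every $i$, every $|w|\le1/n$, and every unit $v\in\C^K$, fewer than $N/2$ indices $j$ satisfy $|f_{ij}(w)v|<n^{-c}$. Then, for independent uniform signs $\sigma_{ij}$,
$$\P\Big(\sep\Big(T+\sum_{i,j}\sigma_{ij}e_if_{ij}\Big)\le n^{-c'}\Big)\le N^{-1/20}.$$
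\end{proposition}

The second proposition will supply the lower bounds on $|f_{ij}(w)v|$.

\begin{proposition}\label{p:rel}
For all constants $\tau,q''>0$ there is a constant $c$ with the following property. Let $\mathcal Y_1,\dots,\mathcal Y_N$ be deterministic sets, each containing at most $n^\tau$ row vectors in $\C^n$, all of norm at least $1/L$. Suppose that vectors from different sets have disjoint supports. Fix a set $I$ of $n-K$ rows. With probability at least $1-n^{-q''}$, the following holds for every $|z|\le3/2$ and every unit $v\in\ker A_I(z)$: fewer than $N/2$ of the sets $\mathcal Y_j$ contain a vector $y$ with $|yv|<n^{-c}$.
\end{proposition}

\noindent\emph{Choice of scales.}
Let $h=\lceil60(q'+1)/\alpha\rceil$, so that $N^{-h/20}\le n^{-q'-1}$. Starting from $a_1=0$, we choose constants for $\ell=1,\dots,h$ in the following order.

\begin{enumerate}
\item Partition the holomorphic $1$ by $K$ functions of norm at most $2L$ on $|w|\le1$ into at most $n^{k_\ell}$ classes, so that two functions in one class differ by at most $n^{-a_\ell}$ on $|w|\le2/n$. A constant $k_\ell$ suffices. Indeed, the Taylor terms of degree at least $k$ contribute at most $4L(2/n)^k$ on the small disk, so it is enough to round a constant number of Taylor coefficients to a grid of mesh $n^{-a_\ell-1}$.

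\item Let $m_\ell=\lceil(k_\ell+q'+2)\log_2n\rceil$, and choose a constant $\tau_\ell$ with $3^{m_\ell}\le n^{\tau_\ell}$.

\item Let $c$ be given by Proposition~\ref{p:rel} for $\tau=\tau_\ell$ and $q''=q'+1$. Put $c_\ell=\max\{c+1,\gamma+3\}$, and let $c_\ell'$ be given by Proposition~\ref{p:scale} for $c_\ell$.

\item Choose $a_{\ell+1}\ge a_\ell$ so that $n^{K(\gamma+3)+2}\,hKN\,n^{-a_{\ell+1}}\le n^{-c_\ell'}/2$.
\end{enumerate}
Set $B'=1+\max_\ell c_\ell'$. We reveal the randomness in four stages.

\medskip\noindent\emph{Stage 1: the blocks.}
Number the rows outside $I$ as $1,\dots,K$, and reveal $\hat x$ and $\tilde x$ from \eqref{e:sym} in these rows. By the Chernoff bound, each of these rows has at least $n^\alpha/4$ active positions, except with probability $Ke^{-n^\alpha/16}$. Among the active positions of row $i$, choose disjoint blocks $S_{\ell ij}$ of size $m_\ell$, for $\ell\le h$ and $j\le N$. There is room for them, since $N\log n=o(n^\alpha)$.

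For $\omega\in\{0,\pm1\}^{S_{\ell ij}}$, let $y(\omega)$ be the row vector with entries $\omega_u\tilde x_{iu}$ for $u\in S_{\ell ij}$ and zeros elsewhere. Let $\mathcal Y_{\ell ij}=\{y(\omega):\omega\ne0\}$. This set has at most $n^{\tau_\ell}$ elements, each of norm between $1/L$ and $L$.

\medskip\noindent\emph{Stage 2: the stable rows.}
Reveal the rows in $I$, which are independent of Stage 1. Except with probability $hKn^{-q'-1}$, the conclusion of Proposition~\ref{p:rel} holds for $\mathcal Y_{\ell i1},\dots,\mathcal Y_{\ell iN}$ for all $\ell$ and $i$. Assume this, and assume that the rows of $A_I(z_0)$ are $\epsilon$-stable. The function $V$ is now fixed.

\medskip\noindent\emph{Stage 3: pairing the sign patterns.}
A sign pattern $\omega\in\{\pm1\}^{S_{\ell ij}}$ contributes the function $y(\omega)V$ to row $i$ of $T$. Split the patterns into pairs whose two contributions lie in the same class of the partition in item 1, leaving at most one pattern unpaired in each class. The probability that the actual pattern is unpaired in some block is at most $hKNn^{-q'-2}\le n^{-q'-1}$. Assume that this does not happen. Reveal the signs outside the blocks and, in each block, the pair $\{\omega,\omega'\}$ containing the actual pattern.

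What remains random is one uniform sign $\sigma_{\ell ij}$ for each block, and these signs are independent. We have
$$T=T_0+\sum_{\ell=1}^h\sum_{i,j}\sigma_{\ell ij}e_if_{\ell ij},\qquad f_{\ell ij}=y\Big(\frac{\omega-\omega'}2\Big)V,$$
where $T_0$ and the $f_{\ell ij}$ have already been revealed. By construction, $|f_{\ell ij}|\le2L$ on $|w|\le1$ and $|f_{\ell ij}|\le n^{-a_\ell}$ on $|w|\le2/n$.

The vector $y((\omega-\omega')/2)$ belongs to $\mathcal Y_{\ell ij}$. For unit $v$, the vector $V(w)v$ lies in $\ker A_I(z)$ and has norm at least $2/3$. So by Stage 2, for each $\ell$ the functions $f_{\ell ij}$ satisfy the hypotheses of Proposition~\ref{p:scale} with $c=c_\ell$.

\medskip\noindent\emph{Stage 4: one scale at a time.}
Let $T_\ell=T_{\ell-1}+\sum_{i,j}\sigma_{\ell ij}e_if_{\ell ij}$, so that $T_h=T$. Each $T_\ell$ is an average of possible values of $T$, so its norm is at most $2L\le n^{\gamma+3}$. By \eqref{e:lip} and item 4,
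$$|\sep(T)-\sep(T_\ell)|\le n^{-c_\ell'}/2.$$
Thus $\sep(T)\le n^{-B'}$ implies $\sep(T_\ell)\le n^{-c_\ell'}$ for every $\ell=1,\dots,h$.

The $\ell$-th of these events depends only on the signs of levels at most $\ell$. By Proposition~\ref{p:scale}, its conditional probability given the signs of levels less than $\ell$ is at most $N^{-1/20}$. Hence all $h$ events hold with probability at most $N^{-h/20}\le n^{-q'-1}$. The probabilities from the four stages add up to at most $n^{-q'}$. \hfill$\square$

\section{The replacement argument at one scale}\label{S:replace}

In this section we prove Proposition~\ref{p:scale}. We first treat Gaussian coefficients and then compare them with signs.

\subsection{Gaussian coefficients}

\begin{lemma}\label{l:gauss}
For every constant $c>0$ there is a constant $c_1$ with the following property. Let $J\subset\{1,\dots,K\}\times\{1,\dots,N\}$. Let $T$ and $f_{ij}$, $(i,j)\in J$, be $K$ by $K$ and $1$ by $K$ holomorphic functions of norm at most $n^c$ on $|w|\le1$. Suppose that for every $i$, every $|w|\le1/n$, and every unit $v\in\C^K$, there is $j$ with $(i,j)\in J$ and $|f_{ij}(w)v|\ge n^{-c}$. Let $T_t=T+\sum_Jt_{ij}e_if_{ij}$, where the $t_{ij}$ are independent standard real Gaussians. Then
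$$\P\big(\sep(T_t)\le n^{-c_1}\big)\le3/n.$$
\end{lemma}

\begin{proof}
We may restrict to the event that all $|t_{ij}|\le n$, which fails with probability at most $1/n$. Put $g_t=\det T_t$. There is $H=n^{O(1)}$, $H\ge1$, such that for all such $t$ the functions $T_t$, $g_t$, and $\partial g_t/\partial t_{ij}$, together with their first three derivatives in $w$, are bounded by $H$ on $|w|\le1/2$.

\emph{Step 1: at most one singular value is small.} We claim that for some $\theta=n^{-O(1)}$, except with probability $1/n$,
\begin{equation}\label{e:corank}
s_{K-1}(T_t(w))>\theta\qquad\text{for all }|w|\le1/n.
\end{equation}
If \eqref{e:corank} fails, then $s_{K-1}(T_t(w))\le2\theta$ at some point of a $(\theta/H)$-net of this disk, and the net has size at most $(3H/\theta)^2$. Fix a net point $w$ and let $\theta'=3\sqrt K\theta$. If $s_{K-1}(T_t(w))\le2\theta$, then by \eqref{e:stabsv} no $K-1$ rows of $T_t(w)$ are $\theta'$-stable. By the deterministic Lemma~\ref{l:select} below, two rows then lie within $\theta'$ of the span of the other $K-2$.

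Fix the two indices and condition on the other $K-2$ rows. Choose a $K$ by $2$ matrix $P$ with orthonormal columns that is annihilated by those rows. Each of the two remaining rows $i$ must satisfy $|(T_t(w))_iP|\le\theta'$.

By hypothesis there is $j$ such that $u=f_{ij}(w)P$ has norm at least $n^{-c}$. Choose a unit $x\in\C^2$ with $ux=0$, and then $j'$ with $|f_{ij'}(w)Px|\ge n^{-c}$. Necessarily $j'\ne j$. Fix all coefficients in row $i$ except $t_{ij}$ and $t_{ij'}$. The inequality $|(T_t(w))_iPx|\le\theta'$ does not involve $t_{ij}$, and it confines $t_{ij'}$ to an interval of length $2\theta'n^c$. Given $t_{ij'}$, the inequality $|(T_t(w))_iP|\le\theta'$ confines $t_{ij}$ to an interval of the same length. So row $i$ satisfies the condition with probability at most $(\theta'n^c)^2$.

The two rows are independent. Hence \eqref{e:corank} fails with probability at most $(3H/\theta)^2K^2(\theta'n^c)^4=O(H^2n^{4c}\theta^2)$, which proves the claim.

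\emph{Step 2: some coefficient moves the determinant.} We have $\partial g_t/\partial t_{ij}=f_{ij}\adj(T_t)e_i$. Under \eqref{e:corank}, the adjugate has norm at least $\theta^{K-1}$, so one of its columns has norm at least $\theta^{K-1}/K$. Therefore, for each $|w|\le1/n$, some $(i,j)\in J$ satisfies
$$\Big|\frac{\partial g_t}{\partial t_{ij}}(w)\Big|\ge\theta_1:=n^{-c}\theta^{K-1}/K.$$

\emph{Step 3: few values of that coefficient are bad.} Fix $(i,j)$ and all other coefficients, and write $s=t_{ij}$. Since $s$ affects only one row, $g_t=u_0+su_1$ for holomorphic functions $u_0,u_1$ not depending on $s$. Let $0<\delta\le\min\{1/n,\theta_1/(4H)\}$ and $\eta=\theta_1^2\delta^3/(2H)$. Call $w$ a \emph{witness} for $s$ if
$$|w|\le1/n,\qquad|u_1(w)|\ge\theta_1,\qquad|g_t(w)|\le\eta,\qquad|g_t'(w)|\le\eta.$$
Put $\varphi=-u_0/u_1$. Since $\varphi-s=-g_t/u_1$, a witness satisfies $|\varphi(w)-s|\le\delta^3$ and $|\varphi'(w)|\le\delta^3$.

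Cover $|w|\le1/n$ by at most $\delta^{-2}$ disks of radius $\delta$. On a disk that contains a witness we have $|u_1|\ge\theta_1/2$, so $|\varphi'''|\le H_1$ there, for some $H_1=n^{O(1)}$ independent of $\delta$. Let $w$ and $w'$ be witnesses for $s$ and $s'$ in the same disk. The trapezoid rule along the segment from $w$ to $w'$ gives
$$\Big|\varphi(w')-\varphi(w)-\frac{w'-w}2\big(\varphi'(w)+\varphi'(w')\big)\Big|\le\frac{H_1|w'-w|^3}{12}.$$
It follows that $|s-s'|\le(H_1+4)\delta^3$. So the values of $s$ that have a witness are covered by $\delta^{-2}$ intervals of this length, and they have probability at most $(H_1+4)\delta$.

Choose $\delta=n^{-O(1)}$ so small that $KN(H_1+4)\delta\le1/n$. By Step 2, if \eqref{e:corank} holds and $\sep(T_t)\le\eta$, then some $t_{ij}$ has a witness. A union bound over $(i,j)$ proves the lemma with any $c_1$ such that $n^{-c_1}\le\eta$.
\end{proof}

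\subsection{Replacing signs by Gaussians}

A subset of $\R^d$ has \emph{complexity at most $s$} if it is a Boolean combination of at most $s$ polynomial inequalities of degree at most $s$. We use the Tarski--Seidenberg theorem in the following standard form (see \cite{BPR}): the complexity of a coordinate projection of such a set is bounded in terms of $s$ and $d$ alone.

\begin{lemma}\label{l:lind}
Let $S\subset\R^d$ have complexity at most $s$. Let $x,u_1,\dots,u_m\in\R^d$ and $\eta>0$, and put $\Sigma=\eta^2\Id+\sum_ju_ju_j^{\mathsf T}$. Suppose that $u_j^{\mathsf T}\Sigma^{-1}u_j\le\beta\le1$ for all $j$. Let the uniform signs $\sigma_j$, the standard Gaussians $t_j$, and the standard Gaussian vector $G\in\R^d$ be independent. Then
$$\P\Big(x+\eta G+\sum_j\sigma_ju_j\in S\Big)\le\P\Big(x+\eta G+\sum_jt_ju_j\in S\Big)+O_{s,d}(\beta^{1/8}).$$
\end{lemma}

\begin{proof}
Apply the map $y\mapsto\Sigma^{-1/2}(y-x)$, which preserves complexity. The random vector on the right is now standard Gaussian. The new vectors $u_j$ satisfy $|u_j|^2\le\beta$ and $\sum|u_j|^2\le d$.

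For $0<\delta\le1$ let $S_\delta=S+[-\delta,\delta]^d$. Convolving the indicator of $S_\delta$ with a smooth bump gives a function $\chi$ with $1_S\le\chi\le1_{S_{2\delta}}$ and third derivatives $O(\delta^{-3})$. Replace the $\sigma_j$ by the $t_j$ one at a time. Their first two moments agree, so by Taylor's theorem the expectation of $\chi$ changes in total by
$$O\Big(\delta^{-3}\sum_j|u_j|^3\Big)=O(\delta^{-3}\beta^{1/2}).$$

The set $S_{2\delta}$ is obtained from $S$ by thickening in each of the $d$ coordinate directions in turn. By the Tarski--Seidenberg theorem, each intermediate set has bounded complexity, so it meets every line in a bounded number of intervals and points. By Fubini's theorem, each thickening adds $O(\delta)$ to the Gaussian measure. Taking $\delta=\beta^{1/8}$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:scale}]
Let $c_1$ be given by Lemma~\ref{l:gauss} for $c+1$. Let $\pi$ send a $K$ by $K$ holomorphic function to its Taylor polynomial of degree less than $k$, which we view as a point of $\R^d$ with $d=2K^2k$. By \eqref{e:lip}, we can choose the constant $k$ so large that
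\begin{equation}\label{e:trunc}
|\sep(\widetilde T)-\sep(\pi\widetilde T+y)|\le n^{-c_1}/3
\end{equation}
whenever $\|\widetilde T\|\le n^{c+2}$ on $|w|\le1$ and $y\in\R^d$ has $|y|\le n^{1-k}$. Let
$$S=\{y\in\R^d:\sep(y)\le2n^{-c_1}/3\}.$$
This is the projection of a set defined by three polynomial inequalities of bounded degree in $y$ and the real and imaginary parts of $w$. Its complexity is therefore bounded by a constant.

Put $\eta=n^{-k}$, $u_{ij}=\pi(e_if_{ij})$, and $\Sigma_J=\eta^2\Id+\sum_Ju_{ij}u_{ij}^{\mathsf T}$. Start with $J$ equal to the set of all pairs. As long as some pair in $J$ has $u_{ij}^{\mathsf T}\Sigma_J^{-1}u_{ij}>N^{-1/2}$, remove it. A removal multiplies $\det\Sigma_J$ by $1-u_{ij}^{\mathsf T}\Sigma_J^{-1}u_{ij}<1-N^{-1/2}$. The determinant always lies between $\eta^{2d}$ and $n^{O(1)}$, so there are at most $O(N^{1/2}\log n)\le N/2$ removals.

Condition on the signs of the removed pairs and absorb their terms into $T$, whose norm is now at most $n^{c+1}$. The set $J$ retains at least $N/2$ pairs for each $i$, so Lemma~\ref{l:gauss} applies. Write $T_\sigma$ and $T_t$ for the sums with sign coefficients and with Gaussian coefficients. Except with probability $1/n$, we have $|G|\le n$ and all $|t_{ij}|\le n$. By \eqref{e:trunc} and Lemma~\ref{l:lind},
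\begin{align*}
\P\big(\sep(T_\sigma)\le n^{-c_1}/3\big)&\le\P(\pi T_\sigma+\eta G\in S)+1/n\\
&\le\P(\pi T_t+\eta G\in S)+O(N^{-1/16})\\
&\le\P\big(\sep(T_t)\le n^{-c_1}\big)+O(N^{-1/16}).
\end{align*}
By Lemma~\ref{l:gauss}, this is at most $N^{-1/20}$. So we may take $c'=c_1+1$.
\end{proof}

\section{Stability of rows under discrete noise}\label{S:stab}

It remains to prove Propositions~\ref{p:tall} and~\ref{p:rel}. Both follow from the fact that a fresh random row is very unlikely to be nearly orthogonal to a kernel vector of the other rows.

\subsection{Kernel vectors}

In this subsection we fix $|z|\le3/2$ and a set $I$ of at least $n-D$ rows, where $D$ is a constant, and we write $A=A(z)$. The exponents $b_0$ and $b$ below do not depend on $D$.

\begin{lemma}\label{l:sparse}
There is a constant $b_0>0$ such that, with probability at least $1-e^{-n^{\alpha/2}}$, every unit $v\in\ker A_I$ has at least $n^{1-\alpha/4}$ coordinates of modulus at least $n^{-b_0}$.
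\end{lemma}

\begin{proof}
Let $h=\lceil3/\alpha\rceil$, and define
$$m_0=1,\qquad m_{\ell+1}=\min\{\lfloor n^{\alpha/2}\rfloor m_\ell,\ \lceil n^{1-\alpha/4}\rceil\},\qquad\beta_\ell=n^{-1}(nL)^{-2\ell}.$$
Then $m_h=\lceil n^{1-\alpha/4}\rceil$. Define $b_0$ by $n^{-b_0}=\beta_h$.

Every unit vector has a coordinate of modulus at least $\beta_0$. So if $v$ violates the conclusion, then for some $\ell<h$ it has at least $m_\ell$ coordinates of modulus at least $\beta_\ell$, and fewer than $m_{\ell+1}$ of modulus at least $\beta_{\ell+1}$. Replace the coordinates of modulus less than $\beta_{\ell+1}$ by zero, and round the others to $\beta_{\ell+1}(\Z+\ii\Z)$. There are at most $\exp(O(m_{\ell+1}\log n))$ possibilities for the resulting vector $u$. It has at least $m_\ell$ coordinates of modulus at least $\beta_\ell/2$, and
\begin{equation}\label{e:sp}
|A_iu|\le L\sqrt n\,\beta_{\ell+1}\le\beta_\ell/(2L)\qquad\text{for all }i\in I.
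\end{equation}

Fix $u$ and a set $S$ of $m=\min\{m_\ell,\lfloor1/p_0\rfloor\}$ of these large coordinates. For $i\in I\setminus S$, some position $(i,j)$ with $j\in S$ is active with probability at least $p_0m/2$. In that case, changing the sign $\sigma_{ij}$ changes $A_iu$ by at least $2\beta_\ell/L$, so at most one of the two signs is consistent with \eqref{e:sp}. Thus row $i$ satisfies \eqref{e:sp} with probability at most $1-p_0m/4$.

There are at least $n/2$ such rows, so \eqref{e:sp} has probability at most $\exp(-\frac18\min\{n^\alpha m_\ell,n/2\})$. Since $m_{\ell+1}\log n=o(\min\{n^\alpha m_\ell,n\})$, a union bound over $\ell$ and $u$ finishes the proof.
\end{proof}

For $v\in\C^n$ and $r>0$, define the concentration function
$$\rho(v,r)=\max_i\ \sup_{y\in\C}\P(|X_iv-y|\le r).$$
Since $|X_i|\le L$, we have
\begin{equation}\label{e:rho}
\rho(u,r)\le\rho(v,r+L|u-v|).
\end{equation}

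\begin{proposition}\label{p:poor}
For every constant $a\ge2$ there is a constant $b=b(a)>0$ such that, with probability at least $1-2e^{-n^{\alpha/2}}$, every unit $v\in\ker A_I$ satisfies $\rho(v,n^{-b})\le n^{-a}$.
\end{proposition}

\begin{proof}
\emph{Step 1: a Fourier bound.} Let $\zeta$ have the distribution of $\xi-\xi'$ conditioned on $|\xi-\xi'|\ge n^{-\gamma}$, so that $|\zeta|\ge1/L$. For $t\in\C$ put
$$\psi(t)=\frac{p_0}2\,\E\big(1-\cos\re(t\zeta)\big)\in[0,1].$$
Then $|\E e^{\ii\re(t\xi)}|^2=\E\cos\re(t(\xi-\xi'))\le1-2\psi(t)\le e^{-2\psi(t)}$. Let $\mu_r$ be the Gaussian probability measure on $\C$ with $\int e^{\ii\re(ty)}d\mu_r(t)=e^{-|y|^2/r^2}$. For a set $J$ of coordinates let
$$Q_J(v,r)=\int\exp\Big(-\sum_{j\in J}\psi(tv_j)\Big)d\mu_r(t),$$
and write $Q(v,r)$ when $J$ contains all coordinates. The indicator of $|y|\le r$ is at most $e\cdot e^{-|y|^2/r^2}$, and the missing diagonal entry of a row costs another factor of at most $e$. Hence
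\begin{equation}\label{e:esseen}
\rho(v,r)\le8Q(v,r).
\end{equation}

\emph{Step 2: choice of a scale.} Put
$$k=\lfloor n^{\alpha/5}\rfloor,\qquad h=\lceil10(a+1)/\alpha\rceil,\qquad r_\ell=n^{-b}(L^2n^{2a+3})^\ell,$$
where $b$ is chosen so that $r_{h+1}=n^{-b_0}$. Assume the conclusion of Lemma~\ref{l:sparse}, and suppose that a unit $v\in\ker A_I$ has $\rho(v,r_0)>n^{-a}$.

Round the coordinates of $v$ to $\frac{r_0}{nL}(\Z+\ii\Z)$, obtaining $v'$ with $L|v-v'|\le r_0$. By \eqref{e:rho} and \eqref{e:esseen}, we have $n^{-a}/8\le Q(v',r_\ell)\le1$ for all $\ell\ge1$. So there is $1\le\ell\le h$ with
\begin{equation}\label{e:flat}
Q(v',r_{\ell+1})\le n^{\alpha/10}Q(v',r_\ell).
\end{equation}
Write $r=r_\ell$ and $Q_J=Q_J(v',r)$. Every $J$ satisfies $Q_J\ge Q(v',r)\ge n^{-a}/8$.

\emph{Step 3: a few coordinates constrain the others.} Let $\nu_J$ be the probability measure with density $Q_J^{-1}\exp(-\sum_{j\in J}\psi(tv_j'))$ with respect to $\mu_r$. Define
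$$d_J(y)=\Big(\int\E\big(1-\cos\re(t\zeta y)\big)\,d\nu_J(t)\Big)^{1/2}.$$
This is $2^{-1/2}$ times the $L^2$ norm of $1-e^{\ii\re(t\zeta y)}$, so $d_J(y+y')\le d_J(y)+d_J(y')$. Since $e^{-x}\le1-x/2$ on $[0,1]$, every $j\notin J$ satisfies
$$Q_{J\cup\{j\}}\le\big(1-p_0d_J(v_j')^2/4\big)Q_J.$$
Starting from $J=\emptyset$, add a coordinate $j\notin J$ with $d_J(v_j')>1/(2k)$ as long as one exists. The process ends with
$$|J|\le16k^2p_0^{-1}\log(8n^a)\le n^{1-\alpha/2}.$$
All $v_j'$ with $j\notin J$ then lie in $\Omega=\{y\in\C:d_J(y)\le1/(2k)\}$. The set $\Omega$ is determined by the \emph{datum} $(\ell,J,v'|_J)$, and there are $e^{o(n)}$ possible data.

\emph{Step 4: the set $\Omega$ is small.} Suppose that $y_1,\dots,y_s$ are $Lr$-separated and $d_J(y_i)\le1/2$ for all $i$. By Cauchy--Schwarz and $\nu_J\le Q_J^{-1}\mu_r$,
$$\Big(\frac{3s}4\Big)^2\le\int\E\Big|\sum_ie^{\ii\re(t\zeta y_i)}\Big|^2d\nu_J(t)\le\frac1{Q_J}\sum_{i,i'}e^{-|y_i-y_{i'}|^2/(Lr)^2}=O(s/Q_J).$$
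Thus, for an absolute constant $C$,
\begin{equation}\label{e:pack}
s\le C/Q_J\le8Cn^a.
\end{equation}
Let $R=Lrn^{2a+1}$. For each datum, fix a maximal $R$-separated subset $\Gamma$ of $\Omega$ containing $0$, and let $m=|\Gamma|$. By \eqref{e:pack}, $m\le8Cn^a$. If $m=1$, then $|v_j|\le R+r_0<n^{-b_0}$ for all $j\notin J$, contrary to Lemma~\ref{l:sparse}. So $m\ge2$.

Projection to a uniformly random real direction shortens a given segment by a factor of more than $m^2$ with probability at most $m^{-2}$. So in some direction the projections of the points of $\Gamma$ are separated by $R/m^2\ge Lr$. List these points as $y_1,\dots,y_m$ in order of their projections. The points
$$(k-j)y_i+jy_{i+1},\qquad1\le i<m,\quad0\le j<k,$$
are $Lr$-separated, and $d_J\le1/2$ at each of them. There are $k(m-1)\ge km/2$ of them, so \eqref{e:pack} gives
\begin{equation}\label{e:gain}
Q(v',r)\le Q_J\le2C/(km).
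\end{equation}

\emph{Step 5: the union bound.} Form $u$ from $v'$ by moving each coordinate outside $J$ to a nearest point of $\Gamma$. Then $L|u-v'|\le L\sqrt nR\le r_{\ell+1}/4$, and therefore
\begin{equation}\label{e:rows}
|A_iu|\le r_{\ell+1}/2\qquad\text{for all }i\in I.
\end{equation}
By \eqref{e:rho}, \eqref{e:esseen}, \eqref{e:flat}, and \eqref{e:gain},
\begin{equation}\label{e:u}
\rho(u,r_{\ell+1}/2)\le\rho(v',r_{\ell+1})\le\frac{16Cn^{\alpha/10}}{km}\le\frac{n^{-\alpha/20}}m.
\end{equation}
Each datum leaves at most $m^n$ choices of $u$. For a fixed $u$ satisfying \eqref{e:u}, the event \eqref{e:rows} has probability at most $(n^{-\alpha/20}/m)^{n-D}$. The total probability is at most
$$e^{o(n)}(8Cn^a)^Dn^{-\alpha(n-D)/20}\le e^{-n}.$$
Adding the failure probability in Lemma~\ref{l:sparse} proves the proposition.
\end{proof}

\subsection{From kernel vectors to stable families}

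\begin{lemma}\label{l:select}
Consider a finite family of more than $r$ vectors, where $r\ge0$. If no $r+1$ of them are $\delta$-stable, then there are $r$ of them whose span is within distance $\delta$ of each of the others.
\end{lemma}

\begin{proof}
This is clear if the family has rank at most $r$. Otherwise, choose $r$ vectors of maximal volume, where volume means the square root of the Gram determinant. Adjoin any vector $y$ of the family outside their span. The distance from one of these $r+1$ vectors to the span of the other $r$ is the total volume divided by the volume of the other $r$. By maximality, this distance is smallest for $y$. Since the $r+1$ vectors are not $\delta$-stable, it is less than $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:tall}]
Take $b=b(a)$ from Proposition~\ref{p:poor}. On the event in question, Lemma~\ref{l:select} gives a set $I'\subset I$ of size $r$ such that every $A_i(z)|_W$ with $i\in I\setminus I'$ is within $n^{-b}$ of the span of those with $i\in I'$. There are at most $n^{|I|-r}$ choices of $I'$.

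Fix $I'$ and condition on its rows. Since $r<\dim W$, we can choose a unit $v\in W$ with $A_{I'}(z)v=0$. Except with probability $2e^{-n^{\alpha/2}}$, we have $\rho(v,n^{-b})\le n^{-a}$. Each of the other $|I|-r$ rows must satisfy $|A_i(z)v|\le n^{-b}$, and these rows are independent. So the probability is at most
$$n^{|I|-r}\big(n^{-a(|I|-r)}+2e^{-n^{\alpha/2}}\big)\le2n^{-(a-1)(|I|-r)},$$
where we used $|I|-r\le D$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:rel}]
Let $a=\tau+3$ and $b=b(a)$, and define $c$ by $n^{-c}=n^{-b-2}/L^2$. Choose an $(n^{-b-1}/L)$-net of $|z|\le3/2$ of size at most $n^{c_2}$, where $c_2$ is a constant. Let $D\ge K$ be a constant integer, chosen below. Note that $D<N/2$.

If the conclusion fails, then there are $z$, a unit $v\in\ker A_I(z)$, and vectors $y_1,\dots,y_D$ from distinct sets with $|y_jv|<n^{-c}$ for all $j$. Let $W=\bigcap_j\ker y_j$. The $y_j$ are orthogonal and have norm at least $1/L$. So $\dim W=n-D$, and the projection $v'$ of $v$ to $W$ satisfies
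$$|v-v'|\le\sqrt DLn^{-c}\le n^{-b-1}/L.$$
For the net point $z'$ nearest to $z$, we get $|A_I(z')v'|\le2n^{-b-1}$ from \eqref{e:L}, while $|v'|\ge1/2$. By \eqref{e:stabsv}, no $n-D$ of the vectors $A_i(z')|_W$, $i\in I$, are $n^{-b}$-stable.

For fixed $z'$ and $W$, Proposition~\ref{p:tall} with $r=n-D-1$ bounds the probability of this by $2n^{-(a-1)(D+1-K)}$. There are at most $n^{c_2}(Nn^\tau)^D\le n^{c_2+(a-2)D}$ choices of $z'$ and $W$. The total probability is at most $2n^{c_2+(a-1)(K-1)-D}$, which is at most $n^{-q''}$ if $D$ is large enough.
\end{proof}

This completes the proofs of Proposition~\ref{p:local}, Theorem~\ref{t:holo}, and Theorem~\ref{t:main}.

\section{Proofs of the applications}\label{S:apppf}

\subsection{Proofs of Theorems~\ref{t:fixed} and~\ref{t:graph}}\label{ss:fixed}

For Theorem~\ref{t:fixed}, replace by zero each entry of $X_n$ whose modulus exceeds $n^{(q+3)/\theta}$. By Markov's inequality, this changes the matrix with probability $O(n^{-q-1})$. Since $x$ is not constant, there is $c>0$ with $\P(|x-x'|\ge c)\ge2c$, where $x'$ is an independent copy. For large $n$, the corresponding probability for the truncated entries is at least $c$. So $\delta$ times the truncated matrix is a $(1/2,\gamma')$-noise matrix with $\gamma'=\gamma+1+(q+3)/\theta$. Now apply Theorem~\ref{t:main} with $q+1$ in place of $q$.

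For Theorem~\ref{t:graph}, two independent off-diagonal entries differ by $1$ with probability $2p(1-p)\ge\min\{p,1-p\}$. So $A_n$ is an $(\alpha,1)$-noise matrix, and Theorem~\ref{t:main} applies with $M=0$. \hfill$\square$

\subsection{Proof of Theorem~\ref{t:sparse}}\label{ss:sparse}

Two independent entries of $X_n$ differ with probability $2p-3p^2/2\ge p/2$. Under the hypothesis of (i), $n^{-\gamma}X_n$ is therefore an $(\alpha/2,\gamma)$-noise matrix, and Theorem~\ref{t:main} applies.

For (ii), let $E=n^{-\gamma}X_n$, so that $\|E\|\le1/n$. Since $M$ is Hermitian, the eigenvalues of $M+tE$ lie within $1/n$ of $\{0,1\}$ for $0\le t\le1$. By continuity, $M+E$ has exactly two eigenvalues of modulus at most $1/n$, counted with multiplicity. Split $E$ into blocks according to $\{1,2\}$ and its complement. Taking a Schur complement shows that each of these two eigenvalues $\lambda$ is an eigenvalue of
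\begin{equation}\label{e:walk}
E_{11}+\sum_{k\ge0}(\lambda-1)^{-k-1}E_{12}E_{22}^kE_{21}.
\end{equation}

Fix a positive integer $\ell>B$, and consider the directed graph of nonzero entries of $X_n$. A shortest walk of positive length from $\{1,2\}$ to $\{1,2\}$ has distinct edges. So the probability that there is such a walk of length at most $\ell$ is at most
$$\sum_{k=1}^\ell4n^{k-1}p^k\le n^{-1+o(1)}.$$
If there is none, then $E_{11}=0$ and the terms of \eqref{e:walk} with $k+2\le\ell$ vanish. Both eigenvalues then have modulus $O(n^{-\ell-1})$, and so $\gap(M+E)<n^{-B}$. \hfill$\square$

\end{document}
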